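\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Spanning Tree Covers with Optimal Size and Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
Given a connected undirected graph $G$ with $n$ vertices and non-negative edge weights, and an integer $k\geq 1$, we
construct $O(k^2n^{1/k})$ spanning trees of $G$ such that every pair of vertices has stretch at most $2k-1$ in one of them.
The best previous construction, due to Elkin and Shabat, has stretch $(2+\epsilon)k$ and uses
$O(\epsilon^{-1}n^{1/k}\log^2n)$ trees. We also prove that for every fixed $k$, stretch below $2k+1$ requires
$\Omega(n^{1/k})$ trees. This lower bound does not assume the girth conjecture of Erd\H{o}s. Together, the two results
determine the worst-case size of a spanning tree cover for every constant stretch $\alpha\geq 1$: it is
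$\Theta(n^{1/\lfloor(\alpha+1)/2\rfloor})$. The same tight bound holds for tree covers of metric spaces without Steiner points.
\end{abstract}
\newpage

\section{Introduction}\label{sec:Intro}
Many tasks involving distances are easy in trees and hard in general graphs. In a tree, a distance query amounts to finding a
lowest common ancestor, and a message can be routed using very little information at each vertex. It is therefore tempting
to replace a network by one of its spanning trees. This may distort distances badly: every spanning tree of the $n$-cycle
puts two neighbors at distance $n-1$.

A remedy is to keep several trees and let each pair of vertices use the one that suits it best. A \emph{spanning tree cover}
of a weighted graph $G=(V,E)$ with \emph{stretch} $\alpha$ is a family of spanning trees of $G$ such that for all $u,v\in V$,
some tree $T$ in the family has $d_T(u,v)\leq\alpha\,d_G(u,v)$. Its \emph{size} is the number of trees. Such covers were
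studied by Gupta, Kumar, and Rastogi~\cite{GKR} for routing, and they are also used for path-reporting distance
oracles~\cite{CCLST,ES25}. There are two common relaxations. In a \emph{metric} cover, the trees have vertex set $V$ and may
join any two vertices $x,y$ by an edge of weight at least $d_G(x,y)$. In a \emph{Steiner} cover, the trees may also have
additional vertices, as long as no distance between vertices of $V$ is shortened.

The basic question is how many trees are needed for a given stretch. Chang, Conroy, Le, Solomon, and Than~\cite{CCLST} noted in
2025 that it was open for all well-studied classes of graphs and metrics. They also observed that the answer seems to agree with
the number of edges per vertex in an optimal spanner, so that the tree structure would come for free. We answer the question for
general graphs and every constant stretch.

\subsection{Tree covers of general graphs}
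An \emph{$\alpha$-spanner} is a subgraph that preserves all distances up to a factor of $\alpha$. Alth\"ofer et al.~\cite{ADDJS}
showed that every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges. The union of the trees in a spanning tree
cover is a spanner, so the natural target is stretch $2k-1$ with $O(n^{1/k})$ trees. The girth conjecture of
Erd\H{o}s~\cite{Erdos}, which is known for $k=1,2,3,5$, would imply that this many trees are needed for any stretch below $2k+1$.

Thorup and Zwick~\cite{TZ} obtained stretch $2k-1$ with subtrees of $G$ having $O(kn^{1+1/k})$ vertices in total. However, their
family has $n$ trees, most of them small, and does not give a cover of small size. Mendel and Naor~\cite{MN} gave a Steiner
cover with stretch $O(k)$ and size $O(kn^{1/k})$. Filtser and Le~\cite{FL} gave one with stretch $2k+\epsilon$ and size
$O(n^{1/k}\log n)$ for fixed $k$ and $\epsilon>0$.

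For spanning trees, progress has been slower. Abraham, Chechik, Elkin, Filtser, and Neiman~\cite{ACEFN} achieved size
$O(kn^{1/k})$ with stretch $O(k\log\log n)$. Very recently, Elkin and Shabat~\cite{ES26} removed the $\log\log n$ factor and
obtained stretch $(2+\epsilon)k$ with $O(\epsilon^{-1}n^{1/k}\log^2n)$ spanning trees. This is the work closest to ours. It
leaves a gap in both parameters. For example, with $\tilde O(\sqrt n)$ trees its stretch exceeds $4$, while the target is
stretch $3$ with $O(\sqrt n)$ trees.

\subsection{Contributions of this paper}
Our main result is that for every integer $k\geq 1$, every connected weighted graph has a spanning tree cover with stretch $2k-1$ and size
$O(k^2n^{1/k})$. The cover can be found in expected polynomial time. For fixed $k$, this strengthens the theorem of
Alth\"ofer et al.: a spanner of the same asymptotic size can be taken to be a union of $O(n^{1/k})$ trees, with each pair finding
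its short path inside one tree. Compared with~\cite{ES26}, the stretch is smaller and the factor $\epsilon^{-1}\log^2n$ is
replaced by $k^2$. To our knowledge, the bound is new even for metric and Steiner covers.

Our second result is a matching lower bound. For every fixed $k$, there are unweighted graphs for which every spanning or metric
cover with stretch less than $2k+1$ has $\Omega(n^{1/k})$ trees. In contrast to the corresponding bound for spanners, this one is
unconditional for all $k$. It also shows that for fixed $k$, the total size of the Thorup-Zwick trees is optimal.

The building block of the upper bound is the shortest path forest of a random set of roots. We analyze it by adapting the
sampling argument in Matou\v{s}ek's embedding into $\ell_\infty$~\cite{Matousek}. Such a forest gives a fixed pair stretch at most
$2k-1$ with probability $\Omega(1/(kn^{1/k}))$, and a union bound then yields a cover that is too large by a logarithmic factor.
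To remove this factor, we show that the probability is higher when the shortest path of the pair has many vertices, or many
vertices close to it. The other pairs are few and have paths with few vertices, and we preserve many of these paths exactly.
Treating near pairs in a sparse exact structure while exploiting slack for far pairs is a technique known from distance oracles,
see Baswana and Kavitha~\cite{BK} and Wulff-Nilsen~\cite{WN}. The additional difficulty here is that the exact paths must be packed
into few forests. Congested vertices obstruct such a packing. We show that there are few of them and use them as the pool from
which new roots are sampled.

For the lower bound, we show that a single tree cannot make much use of short cycles unless some two vertices are joined by
\emph{many} short paths. This lets us replace graphs of high girth by graphs constructed by Conlon~\cite{Conlon}.

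Table~\ref{tab:Covers} compares our bounds with earlier ones.
\begin{table}
\caption{Tree covers of general weighted graphs. Subscripts show what the hidden constants depend on.}\label{tab:Covers}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Stretch & Size & Trees & Reference\\
\hline
$O(k)$ & $O(kn^{1/k})$ & Steiner & \cite{MN}\\
$2k+\epsilon$ & $O_{k,\epsilon}(n^{1/k}\log n)$ & Steiner & \cite{FL}\\
\hline
$O(k\log\log n)$ & $O(kn^{1/k})$ & spanning & \cite{ACEFN}\\
$(2+\epsilon)k$ & $O(\epsilon^{-1}n^{1/k}\log^2n)$ & spanning & \cite{ES26}\\
$2k-1$ & $O(k^2n^{1/k})$ & spanning & this paper\\
\hline
$<2k+1$ & $\Omega_k(n^{1/k})$, under the girth conjecture & spanning & folklore\\
$<2k+1$ & $\Omega_k(n^{1/k})$, unconditionally & spanning or metric & this paper\\
\hline
\end{tabular}
\end{center}
\end{table}

\subsection{Related work}
The opposite end of the tradeoff, with a constant number $t$ of trees, behaves differently. Bartal, Fandina, and
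Neiman~\cite{BFN} obtained stretch $\tilde O(n^{1/t})$, and Chen, Tan, and Xu~\cite{CTX} proved that the stretch must be
polynomial in $n$. The covers in~\cite{ACEFN,BFN,MN} for general graphs and metrics are \emph{Ramsey} covers, meaning that each vertex has one
tree that is good for all pairs containing it. Our covers are not guaranteed to have this property. For metrics, Petruschka,
Petruschka, and Tzalik~\cite{PPT} showed how to turn a Ramsey cover of size $t$ into an ordinary cover of size $O(\sqrt t)$ while
losing a factor of $3$ in stretch.

Restricted graph classes admit much smaller spanning tree covers. Planar graphs have covers with stretch $3$ and logarithmic
size~\cite{GKR}. Stretch $1+\epsilon$ is possible with polylogarithmically many trees in minor-free graphs~\cite{ES25} and with a
constant number of trees in graphs of bounded doubling dimension~\cite{CCLST}.

The rest of the paper has four parts. Section~\ref{sec:Prelim} fixes notation and proves the basic properties of random shortest
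path forests. Section~\ref{sec:Cover} constructs the cover and Section~\ref{sec:Lower} proves the lower bound.
Section~\ref{sec:Concl} lists some open questions.

\section{Definitions, Notation, and Toolbox}\label{sec:Prelim}
Throughout, $G=(V,E)$ is a connected undirected graph with $n\geq 2$ vertices and $m$ edges, and $k\geq 1$ is an integer. We write
$d$ for $d_G$ and put $q=n^{1/k}$. We take all edge weights to be positive. This loses nothing: one can contract each component
formed by zero-weight edges, and afterwards expand it in every tree to a spanning tree of weight zero.

A \emph{pair} is a set $\pi=\{u,v\}$ of two distinct vertices. A forest $F\subseteq G$ \emph{serves} $\pi$ if $u$ and $v$ lie in
the same component of $F$ and $d_F(u,v)\leq(2k-1)d(u,v)$. Every forest extends to a spanning tree of $G$, and this does not change
distances within its components. It therefore suffices to find few forests that together serve all pairs.

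For each pair $\pi=\{u,v\}$, fix a shortest $u$-$v$-path $P_\pi$ in $G$. For $t=0,\ldots,k$, let
\[
  N_t(\pi)=\{x\in V : d(x,z)\leq t\cdot d(u,v)\mbox{ for some vertex $z$ of }P_\pi\}.
\]
These sets increase with $t$, and $N_0(\pi)$ is the vertex set of $P_\pi$. We put $h(\pi)=|N_0(\pi)|$ and $g(\pi)=|N_1(\pi)|$.

\begin{Lem}\label{Lem:Count}
For every real $y\geq 0$, at most $ny$ pairs $\pi$ have $g(\pi)\leq y$.
\end{Lem}
\begin{proof}
Fix $u\in V$ and let $Y$ be the set of vertices $v\neq u$ with $g(\{u,v\})\leq y$. If $v$ is a vertex of $Y$ farthest from $u$,
then $Y\subseteq N_1(\{u,v\})$. Hence $|Y|\leq y$.
\end{proof}

For a non-empty set $A\subseteq V$, let $F_A$ be a shortest path forest with root set $A$. That is, each component of $F_A$
contains exactly one vertex of $A$, and each vertex of $G$ is joined in $F_A$ by a shortest path to one of its nearest vertices in
$A$. One run of Dijkstra's algorithm finds $F_A$ in $O(m+n\log n)$ time. We let $F_\emptyset$ be the forest with no edges.

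\begin{Lem}\label{Lem:Isolate}
Let $\pi$ be a pair and let $0\leq t\leq k-1$. If $A\cap N_{t+1}(\pi)$ consists of a single vertex $c$, and $c\in N_t(\pi)$, then
$F_A$ serves $\pi$.
\end{Lem}
\begin{proof}
Write $\pi=\{u,v\}$ and $D=d(u,v)$. Let $z$ be a vertex of $P_\pi$ with $d(z,c)\leq tD$. Then
$d(u,c)\leq d(u,z)+tD\leq(t+1)D$. Every other vertex of $A$ lies outside $N_{t+1}(\pi)$, so its distance from $u$ exceeds
$(t+1)D$. Thus $c$ is the unique nearest root of $u$. The same holds for $v$, and
\[
  d_{F_A}(u,v)\leq d(u,c)+d(c,v)\leq d(u,z)+d(z,v)+2tD=(2t+1)D\leq(2k-1)D.\qedhere
\]
\end{proof}

The next lemma uses geometrically decreasing sampling probabilities as in~\cite{Matousek}. It allows the roots to come from a
subset $W$, and it allows a head start $a$. Both features will be needed in Section~\ref{sec:Cover}.

\begin{Lem}\label{Lem:Sample}
Let $W\subseteq V$, let $s$ be an integer with $0\leq s<k$, and let $a,\rho\geq 1$ be real numbers with $|W|\leq a\rho^{k-s}$.
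There is a distribution $\mathcal D(W,s,a,\rho)$ over forests of $G$ under which each pair $\pi$ with $|N_s(\pi)\cap W|\geq a$ is
served with probability at least $1/(4k\rho)$.
\end{Lem}
\begin{proof}
Choose $j$ uniformly from $\{1,\ldots,k-s\}$, put each vertex of $W$ into $A$ independently with probability
$p_j=1/(2a\rho^j)$, and output $F_A$.

Consider a pair $\pi$ as in the statement and let $b_t=|N_t(\pi)\cap W|$. Let $r\geq 1$ be the smallest integer with
$b_{s+r}\leq a\rho^r$. It exists and is at most $k-s$, because $b_k\leq|W|\leq a\rho^{k-s}$. Put $t=s+r-1\leq k-1$. Then
\[
  b_t\geq a\rho^{r-1}\qquad\mbox{and}\qquad b_{t+1}\leq a\rho^r.
\]
Here the first inequality is the assumption on $\pi$ if $r=1$, and follows from the minimality of $r$ otherwise. Given that
$j=r$, the hypothesis of Lemma~\ref{Lem:Isolate} holds with probability
\[
  b_tp_r(1-p_r)^{b_{t+1}-1}\geq b_tp_r(1-b_{t+1}p_r)\geq\frac 1{2\rho}\cdot\frac 12.
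\]
The event $j=r$ has probability at least $1/k$.
\end{proof}

Our lower bound rests on the main theorem of Conlon~\cite{Conlon}. He states it for $k\geq 2$; for $k=1$ the complete graph will
do. Here and below, paths are simple, and distinct paths need not be disjoint.

\begin{Lem}[Conlon]\label{Lem:Conlon}
For every $k\geq 1$ there are an integer $\ell\geq 1$ and a constant $\gamma>0$ with the following property. For all sufficiently
large $n$, there is a graph with $n$ vertices and at least $\gamma n^{1+1/k}$ edges in which any two vertices are joined by at
most $\ell$ paths with exactly $k$ edges.
\end{Lem}

\section{A Spanning Tree Cover of Stretch $2k-1$}\label{sec:Cover}
This section constructs a cover of size $O(k^2n^{1/k})$. We begin with the bound that Lemma~\ref{Lem:Sample} gives directly. It
already has the right stretch, and the construction is fast, but it contains a factor of $\log n$.

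\begin{theorem}\label{Thm:Warmup}
Let $G$ be a connected weighted graph with $n$ vertices and $m$ edges, and let $k\geq 1$ be an integer. In
$O(kn^{1/k}(m+n\log n)\log n)$ time, one can compute $O(kn^{1/k}\log n)$ spanning trees which form a cover of stretch $2k-1$
with probability at least $1-1/n$.
\end{theorem}
\begin{proof}
Draw $\lceil 12kq\ln n\rceil$ independent forests from $\mathcal D(V,0,1,q)$ and extend them to spanning trees. By
Lemma~\ref{Lem:Sample}, a fixed pair is served by none of the forests with probability at most $n^{-3}$. There are fewer than
$n^2$ pairs.
\end{proof}

To avoid the union bound, we stop sampling while some pairs are still unserved and finish these separately. We measure a set
$\mathcal P$ of pairs by its \emph{mass}
\[
  \Phi(\mathcal P)=\sum_{\pi\in\mathcal P}h(\pi)^2.
\]
We first show that sets of small mass are cheap to serve. We then show how to reduce the mass of the unserved pairs to
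$(8q)^{k+1}$.

\subsection{Serving a set of small mass}
\begin{Lem}\label{Lem:Mass}
Let $\tau>0$ be a real number and let $\mathcal P$ be a set of pairs with $\Phi(\mathcal P)\leq\tau^{k+1}$. Then all pairs of
$\mathcal P$ can be served by at most $20k^2\tau$ forests.
\end{Lem}
\begin{proof}
If $\tau<1$, then $\mathcal P$ is empty. For $\tau\geq 1$, we find at most $10k^2\tau$ forests such that the pairs of
$\mathcal P$ they leave unserved have mass at most $(\tau/2)^{k+1}$. Repeating this step with $\tau/2,\tau/4,\ldots$ until the
parameter drops below $1$ proves the lemma.

Define the \emph{load} of a vertex $z$ by
\[
  \lambda(z)=\sum_{\pi\in\mathcal P:\ z\in N_0(\pi)}h(\pi),
\]
and let $W=\{z\in V:\lambda(z)>\tau\}$. The loads sum to $\Phi(\mathcal P)$, so $|W|\leq\tau^k$. Call a pair
$\pi\in\mathcal P$ \emph{light} if $P_\pi$ avoids $W$ and \emph{heavy} otherwise.

We color the light pairs greedily in order of non-increasing $h$, so that pairs whose paths share a vertex get different colors.
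Consider a light pair $\pi$ and a vertex $z$ of $P_\pi$. The pair $\pi$, and every earlier pair whose path contains $z$,
contributes at least $h(\pi)$ to $\lambda(z)\leq\tau$. Hence at most $\tau/h(\pi)-1$ earlier paths contain $z$. Summing over the
$h(\pi)$ vertices of $P_\pi$, we see that $P_\pi$ meets at most $\tau-h(\pi)\leq\tau-1$ earlier paths. Thus at most $\tau$ colors
are used. The paths of one color are vertex-disjoint, so they form a forest, and this forest preserves the distances of the
corresponding pairs exactly.

A heavy pair has $|N_0(\pi)\cap W|\geq 1$. Draw $\lceil 4k(k+1)\tau\rceil$ independent forests from $\mathcal D(W,0,1,\tau)$,
which is defined because $|W|\leq\tau^k$. By Lemma~\ref{Lem:Sample}, each heavy pair remains unserved with probability at most
$e^{-(k+1)}$. The expected mass of the unserved pairs is therefore at most $(\tau/e)^{k+1}$. By Markov's inequality, this mass is
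at most $(\tau/2)^{k+1}$ with probability at least $1-(2/e)^{k+1}>2/5$. We repeat the drawing until this happens and keep only the
successful attempt.

The step uses at most $\tau+4k(k+1)\tau+1\leq 10k^2\tau$ forests.
\end{proof}

\subsection{The construction}\label{subsec:Construction}
For $k=1$, the $n$ shortest path trees form a cover of stretch $1$, so let $k\geq 2$. The construction has two phases.

In the first phase, for each integer $i$ with $1\leq i\leq\log_2q$, put $\rho_i=q/2^i\geq 1$ and draw
$\lceil 12k^2i\rho_i\rceil$ independent forests from each of the two distributions
\[
  \mathcal D_i=\mathcal D(V,0,2^{ki},\rho_i)\qquad\mbox{and}\qquad\mathcal D_i'=\mathcal D(V,1,2^{ki}q,\rho_i).
\]
Both are defined, since $2^{ki}\rho_i^k=n$ and $2^{ki}q\rho_i^{k-1}=2^in\geq n$. Let $\mathcal U$ be the set of pairs served by
none of the forests drawn. If $\Phi(\mathcal U)>(8q)^{k+1}$, we discard these forests and run the phase again.

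In the second phase, we apply Lemma~\ref{Lem:Mass} to $\mathcal U$ with $\tau=8q$. Every pair is now served. Extending the
forests of both phases to spanning trees gives a cover of stretch $2k-1$.

\subsection{Bounding the remaining mass}
We show that a run of the first phase succeeds with probability at least $3/4$. Define the \emph{rank} of a pair $\pi$ as the
largest integer $i\geq 0$ such that
\[
  h(\pi)\geq 2^{ki}\qquad\mbox{or}\qquad g(\pi)\geq 2^{ki}q.
\]
The value $i=0$ always qualifies. Either inequality implies $2^{ki}\leq n$, so all ranks are at most $\log_2q$.

A pair of rank $i$ has $h(\pi)<2^{k(i+1)}$ and $g(\pi)<2^{k(i+1)}q$. By Lemma~\ref{Lem:Count}, there are at most $2^{k(i+1)}nq$
such pairs. Their total mass is therefore at most
\begin{equation}\label{eq:Mass}
  2^{k(i+1)}nq\cdot 2^{2k(i+1)}=8^{k(i+1)}q^{k+1}.
\end{equation}

Let $\pi$ have rank $i\geq 1$. If $h(\pi)\geq 2^{ki}$, then Lemma~\ref{Lem:Sample} applies to $\pi$ and $\mathcal D_i$. Otherwise
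$g(\pi)\geq 2^{ki}q$, and the lemma applies to $\pi$ and $\mathcal D_i'$. In both cases,
\begin{equation}\label{eq:Survive}
  \Pr[\pi\in\mathcal U]\leq\left(1-\frac 1{4k\rho_i}\right)^{12k^2i\rho_i}\leq e^{-3ki}.
\end{equation}
The bound $e^{-3ki}$ holds trivially for rank $i=0$ as well. From~(\ref{eq:Mass}), (\ref{eq:Survive}), and $8/e^3<1/2$, we get
\[
  \mathbb E[\Phi(\mathcal U)]\leq 8^kq^{k+1}\sum_{i\geq 0}\left(\frac 8{e^3}\right)^{ki}\leq 2\cdot 8^kq^{k+1}
  =\frac{(8q)^{k+1}}4.
\]
Markov's inequality gives the claimed success probability.

\subsection{Size and running time}
Since $\rho_i\geq 1$, the number of forests kept from the first phase is at most
\[
  2\sum_{i\geq 1}13k^2i\,\frac q{2^i}=52k^2q.
\]
The second phase adds at most $20k^2\cdot 8q=160k^2q$ forests. The hypothesis of Lemma~\ref{Lem:Mass} involves a $(k+1)$st
power, which is why the factor $8^{k+1}$ in the mass costs only a factor of $8$ here.

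After an all-pairs shortest path computation, we can determine the unserved pairs, their mass, the loads, and the greedy coloring
in polynomial time. The second phase has $O(\log n)$ steps. The first phase and each of these steps are repeated $O(1)$ times in
expectation. This proves our main theorem.

\begin{theorem}\label{Thm:Upper}
Let $G$ be a connected undirected graph with $n$ vertices and non-negative edge weights, and let $k\geq 1$ be an integer. Then $G$
has a spanning tree cover with stretch $2k-1$ and at most $212k^2n^{1/k}$ trees. Such a cover can be constructed in expected time
polynomial in $n$ and $k$.
\end{theorem}

\section{Matching Lower Bound}\label{sec:Lower}
In this section, $k\geq 1$ is fixed, and hidden constants may depend on it. We exhibit an unweighted graph with
$\Omega(n^{1+1/k})$ edges in which any one tree gives stretch below $2k+1$ to only $O(n)$ edges.

\paragraph{The graph:}
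We need a connected bipartite version of Conlon's graph in which paths with fewer than $k$ edges are controlled too.

\begin{Lem}\label{Lem:Graph}
There is a constant $L=L(k)$ such that for all sufficiently large $n$, there is a connected bipartite graph $H$ with $n$ vertices
and $\Omega(n^{1+1/k})$ edges in which any two distinct vertices are joined by at most $L$ paths with at most $k$ edges.
\end{Lem}
\begin{proof}
Take the graph of Lemma~\ref{Lem:Conlon} on $n-1$ vertices and pass to a spanning bipartite subgraph with at least half of its
edges. While some vertex has degree between $1$ and $(\ell+2)k$, delete the edges incident to it. This deletes $O(n)$ edges, so the
resulting graph $H_0$ has $\Omega(n^{1+1/k})$ edges. Each of its non-isolated vertices has degree greater than $(\ell+2)k$.

Suppose that two vertices $x$ and $y$ are joined in $H_0$ by $\ell+1$ paths with $j$ edges, where $1\leq j<k$. These paths have at
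most $(\ell+1)k$ vertices in total. By the degree bound, we can greedily grow a path with $k-j$ edges that starts at $y$ and
otherwise avoids these vertices. Appending it to each of the $\ell+1$ paths gives $\ell+1$ paths with $k$ edges and the same
endpoints, contrary to Lemma~\ref{Lem:Conlon}. Hence any two distinct vertices of $H_0$ are joined by at most $k\ell$ paths with
at most $k$ edges.

Form $H$ by adding a new vertex adjacent to one vertex in each component of $H_0$. The new edges are bridges, so $H$ is bipartite.
A path in $H$ between two given vertices is determined by at most two paths in $H_0$, each with prescribed endpoints. Thus
$L=(k\ell)^2$ works.
\end{proof}

\paragraph{Edges captured by a forest:}
Let $F$ be an unweighted forest, whose vertices we call \emph{nodes}. Let $\varphi$ be a homomorphism from $F$ to $H$, that is, a
map sending adjacent nodes to adjacent vertices. We say that $F$ \emph{captures} an edge $uv$ of $H$ if some path in $F$ with at
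most $2k$ edges has its two ends mapped to $u$ and $v$. The main example is a spanning tree of $H$ with the identity map. The
extra generality lets us handle metric covers.

\begin{Lem}\label{Lem:Capture}
If $F$ has $N$ nodes, then it captures at most $kLN$ edges of $H$.
\end{Lem}
\begin{proof}
Root each component of $F$. Given a captured edge $uv$, let $Q$ be a shortest path in $F$ whose ends are mapped to $u$ and $v$.
By minimality, no interior node of $Q$ is mapped to $u$ or $v$. The image of $Q$ is a walk between adjacent vertices of a
bipartite graph, so $Q$ has an odd number $2i+1$ of edges, with $0\leq i\leq k-1$.

The lowest common ancestor of the ends of $Q$ is at distance at least $i+1$ from one of them. Call this end $y$ and the other end
$x$. By symmetry, we may assume that $\varphi(y)=v$ and $\varphi(x)=u$. Let $c$ be the ancestor of $y$ at distance $i+1$. Then $c$
lies on $Q$, and the part of $Q$ from $c$ to $x$ has $i$ edges and does not contain $y$. Its image is a walk from $\varphi(c)$ to
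$u$ that avoids $v$. Shorten this walk to a path and append the edge $uv$. The result is a path in $H$ from $\varphi(c)$ to
$\varphi(y)$ that has at most $k$ edges and ends with the edge $uv$.

So every captured edge is the last edge of a path with at most $k$ edges from $\varphi(c)$ to $\varphi(y)$, where $y$ is a node
and $c$ is one of its $k$ nearest proper ancestors. There are at most $kN$ choices of $(y,c)$, and at most $L$ such paths for
each choice.
\end{proof}

\paragraph{From covers to forests:}
Let $T$ be an edge-weighted tree with $V(T)\subseteq V(H)$ in which each edge $xy$ has weight at least $d_H(x,y)$. We call such a
tree \emph{dominating}. Spanning trees, subtrees of $H$, and the trees of a metric cover are all dominating.

Delete from $T$ each edge $xy$ with $d_H(x,y)>2k$. Replace each remaining edge $xy$ by a path with $d_H(x,y)$ edges whose interior
nodes are new, and map this path onto a shortest $x$-$y$-path of $H$. This gives a forest $F$ with at most $2k|V(T)|$ nodes,
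together with a homomorphism to $H$ that fixes $V(T)$.

Suppose that $uv$ is an edge of $H$ with $u,v\in V(T)$ and $d_T(u,v)<2k+1$. The sum of $d_H(x,y)$ over the edges $xy$ of the
$u$-$v$-path in $T$ is an integer and is at most $d_T(u,v)$, so it is at most $2k$. Hence no edge of this path was deleted, and
$F$ captures $uv$. By Lemma~\ref{Lem:Capture}, there are at most $2k^2L|V(T)|$ such edges $uv$. As $H$ has $\Omega(n^{1+1/k})$
edges, we obtain the lower bound.

\begin{theorem}\label{Thm:Lower}
For every fixed $k\geq 1$ and all sufficiently large $n$, there is a connected unweighted graph $H$ with $n$ vertices such that the
following holds. If $\mathcal T$ is a family of dominating trees, and every edge $uv$ of $H$ has $d_T(u,v)<2k+1$ for some
$T\in\mathcal T$, then
\[
  \sum_{T\in\mathcal T}|V(T)|=\Omega(n^{1+1/k}).
\]
In particular, every spanning or metric tree cover of $H$ with stretch less than $2k+1$ has $\Omega(n^{1/k})$ trees.
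\end{theorem}

For a real number $\alpha\geq 1$, the integer $k=\lfloor(\alpha+1)/2\rfloor$ satisfies $2k-1\leq\alpha<2k+1$. Moreover, a finite
metric space can be viewed as a complete weighted graph. Theorems~\ref{Thm:Upper} and~\ref{Thm:Lower} therefore give the whole
tradeoff for constant stretch.

\begin{theorem}\label{Thm:Tight}
For every fixed $\alpha\geq 1$, the minimum size of a spanning tree cover with stretch $\alpha$, in the worst case over connected
weighted graphs with $n$ vertices, is $\Theta(n^{1/\lfloor(\alpha+1)/2\rfloor})$. The same holds for tree covers of $n$-point
metric spaces without Steiner points.
\end{theorem}

\section{Concluding Remarks}\label{sec:Concl}
We have shown that $O(k^2n^{1/k})$ spanning trees suffice to approximate all distances of a weighted graph within a factor of
$2k-1$. For fixed $k$, this size is optimal up to a constant factor for every stretch from $2k-1$ up to but excluding $2k+1$. The
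proof of optimality does not use the girth conjecture. It does not establish the conjecture either, since the graphs of
Section~\ref{sec:Lower} may have sparse spanners even though they have no small tree covers.

We have not determined the dependence on $k$. Some dependence is necessary: otherwise $k=\lceil\log_2n\rceil$ would give
logarithmic stretch with a constant number of trees, contradicting~\cite{CTX}. Do $O(kn^{1/k})$ trees suffice for stretch
$2k-1$? Our lower bound does not apply to Steiner covers, and it would be interesting to know how much Steiner points can save.
Finally, the cover of Theorem~\ref{Thm:Upper} is built from all-pairs shortest paths, and we leave open whether it can be found as
quickly as that of Theorem~\ref{Thm:Warmup}.

\end{document}
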